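\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rek}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{prob}{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\title[Groups of Hodge Type and Rigid Triples]{Groups of Hodge Type, Hypergeometric Groups, and a Family of Rigid Triples}
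\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Simpson proved that the real Zariski closure of a rigid representation of the fundamental group of a smooth projective variety is a group of Hodge type. We prove the converse for connected semisimple groups, and so determine exactly which connected reductive groups occur. They include $Sp(p,q)$, $F_{4(-20)}$, $E_{8(-24)}$ and the compact forms of $F_4$ and $E_8$. The representations come from triangle groups. We obtain them by placing hypergeometric groups of prescribed signature in a Levi subgroup and deforming. We also note consequences for integral and motivic local systems.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Si} C. Simpson studied rigid representations of the fundamental group of a smooth complex projective variety $X$. A representation $\rho:\pi_1(X)\to GL_n(\C)$ is \emph{properly rigid} if its conjugacy class is open among the homomorphisms from $\pi_1(X)$ to the complex Zariski closure of its image. Its \emph{real Zariski closure} is the smallest real algebraic subgroup of $GL_n(\C)$ containing the image. Simpson showed that if $\rho$ is semisimple and properly rigid, then its real Zariski closure is of \emph{Hodge type}. For a connected reductive group this means that there is a compact maximal torus. The theorem excludes $SL_3(\R)$, for example, and it leaves open the following problem.

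\begin{prob}\label{prob1}
Which connected real reductive groups are the real Zariski closure of a properly rigid representation of the fundamental group of a smooth projective variety?
\end{prob}

Cocompact lattices realize the Hermitian groups, and their Galois conjugates realize many compact groups. This construction cannot reach the types $F_4$ and $E_8$, which have no Hermitian form, or groups such as $Sp(p,q)$. On the other hand, every cocompact triangle group is the fundamental group of a projective surface, so one can try to solve the following more concrete problem.

\begin{prob}\label{prob2}
Let $W$ be a simple real algebraic group with Lie algebra $\fw$. Find elements $y_1,y_2,y_3\in W(\R)$ of finite order which generate a Zariski dense subgroup and satisfy
\begin{equation}\label{rigid}
y_1y_2y_3=1,\qquad \dim\fw^{y_1}+\dim\fw^{y_2}+\dim\fw^{y_3}=\dim\fw .
\end{equation}
\end{prob}

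We call a solution a \emph{dense rigid triple} in $W$. For the unitary groups such triples come from hypergeometric equations, and Beukers and Heckman \cite{BH} showed how to read the real form from the order of the local exponents on the circle. We will see that their results can be carried over to every other type. The outcome is that Simpson's condition, together with semisimplicity, is the only restriction.

\begin{thm}\label{thm1}
For a connected reductive algebraic group $W$ over $\R$, the following are equivalent.
\begin{enumerate}
\item $W$ is the real Zariski closure of a properly rigid representation of the fundamental group of a smooth complex projective variety.
\item $W$ is semisimple and has a compact maximal torus.
\item There are a smooth complex projective surface $X$ and a homomorphism $\rho:\pi_1(X)\to W(\R)$ with Zariski dense image such that $H^1(\pi_1(X),\fw)=0$.
\end{enumerate}
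\end{thm}

The new implication is from (ii) to (iii). We deduce it from the following solution of Problem \ref{prob2}. Simple algebraic groups are taken to be connected, and may have a finite centre.

\begin{thm}\label{thm2}
Every absolutely simple real algebraic group with a compact maximal torus contains a dense rigid triple.
\end{thm}

Up to isogeny, the groups in Theorem \ref{thm2} are the compact simple groups, the classical groups
\[
SU(p,q),\quad SO(2p,q),\quad Sp(p,q),\quad Sp_{2n}(\R),\quad SO^*(2n),
\]
and the exceptional groups
\[
G_{2(2)},\ F_{4(4)},\ F_{4(-20)},\ E_{6(2)},\ E_{6(-14)},\ E_{7(7)},\ E_{7(-5)},\ E_{7(-25)},\ E_{8(8)},\ E_{8(-24)} .
\]

The proof starts from a triple in a proper Levi subgroup which already satisfies the dimension count in \eqref{rigid}. We then move the three conjugacy classes slightly, without changing their dimensions. Under conditions that can be checked by counting roots, this makes the triple Zariski dense. The deformation can be made in any real form containing the original triple, and so a single unitary triple will give all the required real forms of an exceptional group. No computer calculation is used.

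\subsection{Relation to earlier constructions}

The rigidity of lattices mentioned above goes back to Calabi and Vesentini \cite{CV} and Weil \cite{We}. The hypergeometric groups of \cite{BH} give the unitary groups and many orthogonal groups. We treat these known cases again, since it costs nothing to do so.

Rigid local systems with exceptional monodromy on a punctured line were constructed by Dettweiler and Reiter \cite{DR} for $G_2$, and by Yun \cite{Yu} for $G_2$, $E_7$ and $E_8$. Rigid triples in the finite groups $E_8(p)$ and $F_4(p)$ were found by Guralnick and Malle \cite{GM} and by Guralnick, L\"ubeck and Yu \cite{GLY}. The main examples in these papers use a regular unipotent class. In characteristic zero, such a class prevents the local system from extending to a compact curve after a finite cover, and it forces a real form containing the monodromy to be quasi-split. More recently Kr\"amer, Litt and Maculan \cite{KLM} obtained geometric local systems of types $E_6$ and $F_4$ from cubic threefolds. We do not know of any earlier properly rigid representation of a projective fundamental group whose Zariski closure has type $E_8$.

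The idea of deforming a representation out of a proper subgroup in order to make it dense is not ours. Larsen, Lubotzky and Marion \cite{LLM} used it for triangle groups, and Kim and Pansu \cite{KiP} used it for surface groups in real Lie groups. Those deformations stay inside one representation variety, so the dense representations that they produce are not rigid. Here the orders of the generators change during the deformation, and this is what allows us to end at a rigid point.

Our results do not determine which disconnected groups occur, and they make no claim that the images are discrete.

\subsection{Application: Integral and motivic local systems}

Klevdal and Patrikis \cite{KP} proved the following. Let $G$ be a split semisimple group over $\Z$ and $X$ a smooth projective variety. Then a homomorphism $\pi_1(X)\to G(\C)$ with $H^1(\pi_1(X),\fg)=0$, whose image lies in no proper parabolic subgroup, is conjugate into $G(\mathcal O_K)$ for some number field $K$. With Theorem \ref{thm1} this gives the following at once.

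\begin{cor}
Every connected semisimple group of Hodge type is the real Zariski closure of a properly rigid local system on a smooth projective surface which is defined over a ring of algebraic integers.
\end{cor}

F\ae rgeman's theorem \cite{Fa} asserts that an irreducible rigid $G$-local system on a curve, with quasi-unipotent local monodromy and finite abelianization, is of geometric origin. Its proof relies on some results announced as forthcoming. Granting it, Theorem \ref{thm2} shows that every simple group of Hodge type is the real monodromy group of a local system of geometric origin on $\mathbb P^1\setminus\{0,1,\infty\}$. Nothing else in this paper depends on \cite{Fa}.

\subsection{Notation}
We write $e(x)=\exp(2\pi i x)$. A matrix has \emph{exponents} $(a_1,\dots,a_n)$ if it is conjugate to the diagonal matrix with entries $e(a_j)$. If $V$ is a module and $x$ is an element or a tuple of elements acting on it, then $V^x$ is the subspace of fixed vectors. Groups act on their Lie algebras by the adjoint action, and we usually omit $\Ad$.

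\section{Some Preliminary Definitions and Notation}\label{sec2}

Let $G$ be a complex simple group of adjoint type and rank $r$. Let $T$ be a maximal torus, $\Phi$ the root system, and $N=|\Phi|/2$. Fix a compact real form of $G$ containing the maximal compact subgroup $T_c$ of $T$, and let $\sigma$ be the corresponding conjugation. For $s\in T$ with $s^2=1$, put
\[
G_s=\{g\in G: s\sigma(g)s^{-1}=g\},
\]
with real Lie algebra $\fg_s$. Up to isomorphism, the groups $G_s$ are exactly the real forms of $G$ with a compact maximal torus \cite[Chapter VI]{Kn}. A maximal compact subgroup of $G_s$ has dimension
\begin{equation}\label{dimk}
r+\#\{\alpha\in\Phi:\alpha(s)=1\}.
\end{equation}
When $G$ is exceptional, this dimension determines the real form.

Let $L\supset T$ be a Levi subgroup, and let $\fz$ be the centre of its Lie algebra $\fl$. Decomposing under $\fz$ gives
\[
\fg=\fl\oplus\bigoplus_{\gamma\neq0}V_\gamma .
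\]
Each $V_\gamma$ is an irreducible $L$-module \cite{ABS}, and $V_{-\gamma}$ is its dual. If $L$ is a maximal proper Levi subgroup, this decomposition is a $\Z$-grading, and $\fg$ is generated by $\fl$ and the two pieces of degree $\pm1$.

For a triple $x=(x_1,x_2,x_3)$ in $L$ and an $L$-module $V$, define the \emph{defect}
\[
\delta(V)=\dim V-\dim V^{x_1}-\dim V^{x_2}-\dim V^{x_3}.
\]
It is additive in $V$ and is unchanged by duality.

\begin{defi}\label{seed}
Suppose that $L\ne G$. A \emph{seed} for $G_s$ in $L$ is a triple $x$ in $L\cap G_s$ with $x_1x_2x_3=1$, each $x_i$ being conjugate under $L\cap G_s$ to an element of $T_c$, which satisfies the following conditions.
\begin{enumerate}
\item[(S1)] The Zariski closure of $\langle x_1,x_2,x_3\rangle$ contains $[L,L]$, and no one-dimensional $V_\gamma$ is fixed by all three elements.
\item[(S2)] If $\fz_i\subset\fl$ is the centre of $\fg^{x_i}$, then $\fz_1+\fz_2+\fz_3$ maps onto $\fz$ under the projection $\fl\to\fz$.
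\item[(S3)] The Lie algebra $\fg$ is generated by $\fl$ and those $V_\gamma$ with $\delta(V_\gamma)>0$.
\item[(S4)] $\delta(\fg)=0$.
\end{enumerate}
\end{defi}

\begin{rek}\label{counting}
Suppose that $x_i$ is conjugate in $L$ to $e(X_i)$, where $X_i\in\ft$. We then call $X_i$ an \emph{exponent} of $x_i$, and put
\[
\Phi_i=\{\alpha\in\Phi:\alpha(X_i)\in\Z\},\qquad N_i=|\Phi_i|/2 .
\]
The dimension of $V_\gamma^{x_i}$ is the number of roots of $V_\gamma$ in $\Phi_i$. The space $\fz_i$ is conjugate under $L$ to the common kernel of the roots in $\Phi_i$, and so has the same projection to $\fz$. Condition (S4) reads
\begin{equation}\label{count}
N_1+N_2+N_3=N-r .
\end{equation}
\end{rek}

\section{The connection between rigid triples and projective surfaces}

In this section we deduce Theorem \ref{thm1} from Theorem \ref{thm2}. The first ingredient is a computation of Weil \cite{We}, which we will also need later. Let $y=(y_1,y_2,y_3)$ be a triple with product $1$ acting on a module $V$. A \emph{cocycle} is a triple $u\in V^3$ with
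\begin{equation}\label{cocycle}
u_1+y_1u_2+y_1y_2u_3=0,
\end{equation}
and a \emph{coboundary} is a triple of the form $u_i=(1-y_i)v$ with $v\in V$.

\begin{lem}\label{weil}
Let $y$ be a triple with product $1$ in a semisimple group with Lie algebra $\fg$.
\begin{enumerate}
\item As each $u_i$ runs over $(1-y_i)\fg$, the left side of \eqref{cocycle} runs over the orthogonal complement of $\fg^y$ for the Killing form.
\item Suppose that $y_i$ has finite order $p_i$ and that $\fg^y=0$. Let
\[
\Delta=\langle\gamma_1,\gamma_2,\gamma_3\mid\gamma_1^{p_1}=\gamma_2^{p_2}=\gamma_3^{p_3}=\gamma_1\gamma_2\gamma_3=1\rangle
\]
act through $\gamma_i\mapsto y_i$. Then $\dim H^1(\Delta,\fg)=\dim\fg-\sum_i\dim\fg^{y_i}$.
\end{enumerate}
\end{lem}

\begin{proof}
A vector is orthogonal to $(1-y_1)\fg$ exactly when $y_1$ fixes it. Such a vector is orthogonal to $y_1(1-y_2)\fg$ exactly when $y_2$ also fixes it, and then the third condition is automatic. This proves (i).

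The relation $\gamma_i^{p_i}=1$ says that a cocycle on $\Delta$ takes a value in $(1-y_i)\fg$ at $\gamma_i$. By (i), the cocycles on $\Delta$ therefore form a space of dimension $\sum_i(\dim\fg-\dim\fg^{y_i})-\dim\fg$. The coboundaries form a space of dimension $\dim\fg$.
\end{proof}

The second ingredient is also well known.

\begin{lem}\label{serre}
A finite product of cocompact Fuchsian groups is the fundamental group of a smooth projective surface.
\end{lem}

\begin{proof}
Let $\Delta$ be a cocompact Fuchsian group acting on the upper half plane $\mathbb H$, and let $\Pi$ be a torsion-free normal subgroup of finite index. By a theorem of Serre \cite{Se}, the finite group $\Delta/\Pi$ acts freely on some simply connected smooth projective variety $Y$ of dimension at least $2$. Then $\Delta$ acts freely on $\mathbb H\times Y$. The quotient is the quotient of $(\mathbb H/\Pi)\times Y$ by a finite group acting freely, so it is smooth and projective, and its fundamental group is $\Delta$. Now take products, and cut down to a surface by the Lefschetz hyperplane theorem.
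\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm1}} (using Theorem~{\rm\ref{thm2}})]
Assume (i). By \cite[Lemma 4.5]{Si}, the group $W$ is of Hodge type and the complex Zariski closure is $W_\C$. If $W$ were not semisimple, then $\pi_1(X)$ would have dense image in the nontrivial torus $W_\C/[W_\C,W_\C]$, and so would admit a nonzero homomorphism $\phi$ to $\Z$. Multiplying $\rho$ by $z^{\phi}$, with $z$ near $1$ in the connected centre, would give a nontrivial deformation. Thus (ii) holds.

Assume (ii). Then $W$ is the quotient of a product $W_1\times\dots\times W_k$ of simple real groups by a finite central subgroup. Each factor has a compact maximal torus, and so is absolutely simple. Theorem \ref{thm2} and Lemma \ref{weil} give triangle groups $\Delta_j$ and Zariski dense homomorphisms $\Delta_j\to W_j(\R)$ with $H^0(\Delta_j,\fw_j)=H^1(\Delta_j,\fw_j)=0$. Since $\Delta_j$ is not virtually abelian, it is a cocompact Fuchsian group. The product $\prod\Delta_j$ has dense image in $W$, and $H^1(\prod\Delta_j,\fw)=0$ by the K\"unneth formula. Lemma \ref{serre} now gives (iii).

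Finally assume (iii), and embed $W$ in some $GL_n(\R)$. The real and complex Zariski closures of $\rho$ are $W$ and $W_\C$. The vanishing of $H^1$ implies that $\rho$ is rigid in $W_\C$, by \cite{We}. This is (i).
\end{proof}

\section{The connection between seeds and rigid triples}

The purpose of this section is to prove the following.

\begin{prop}\label{deform}
If $G_s$ has a seed, then the identity component of $G_s$ contains a dense rigid triple.
\end{prop}

Fix a seed $x$ in $L$. Each $V_\gamma$ is irreducible under $[L,L]$, so (S1) gives
\begin{equation}\label{fixed}
\fg^x=\fz .
\end{equation}
Let $Z_i\subset L\cap G_s$ be the compact torus with complexified Lie algebra $\fz_i$. If $x_i\in T_c$, then $Z_i$ is the identity component of the common kernel of the roots in $\Phi_i$ on $T_c$. From this description we see that $x_i$ has finite order modulo $Z_i$, so that $D_i=\langle x_i\rangle Z_i$ is a compact abelian group. We also see that
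\begin{equation}\label{samecent}
\fg^{x_i\zeta}=\fg^{x_i}\quad\text{for all $\zeta\in Z_i$ near $1$.}
\end{equation}
For $(g,\zeta)\in G_s^3\times Z_1\times Z_2\times Z_3$ put
\[
y_i=g_i\,x_i\zeta_i\,g_i^{-1},\qquad m(g,\zeta)=y_1y_2y_3,\qquad\mathcal M=m^{-1}(1).
\]
Let $o\in\mathcal M$ be the point where all $g_i$ and $\zeta_i$ equal $1$. We begin by finding a suitable direction in which to leave $o$.

\begin{lem}\label{curve}
There is a smooth curve $\tau\mapsto(g(\tau),\zeta(\tau))$ in $\mathcal M$, passing through $o$ at $\tau=0$, along which
\[
\Ad y_i(\tau)=\bigl(1+\tau\ad u_i+O(\tau^2)\bigr)\Ad x_i .
\]
Here $u$ is a cocycle for $x$ whose component $u^\gamma$ in $V_\gamma$ is not a coboundary whenever $\delta(V_\gamma)>0$.
\end{lem}

\begin{proof}
The differential of $m$ at $o$ sends $(v,w)$ to $u_1+x_1u_2+x_1x_2u_3$, where $u_i=(1-x_i)v_i+w_i$. By Lemma \ref{weil}(i) and \eqref{fixed}, a vector orthogonal to its image lies in $\fz$. Being fixed by the $x_i$, this vector is also orthogonal to each $\fz_i$, so it vanishes by (S2). Hence $m$ is a submersion at $o$. It follows that $\mathcal M$ is a manifold near $o$, with tangent space $\ker dm$.

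For an $L$-module $V$, let $C(V)$ be the space of cocycles with $u_i\in(1-x_i)V$. Then
\[
\dim C(V)\ge\sum_i(\dim V-\dim V^{x_i})-\dim V=\dim V+\delta(V).
\]
If $\delta(V)>0$, then $C(V)$ is therefore larger than the space of coboundaries. Now $C(\fg)=C(\fl)\oplus\bigoplus C(V_\gamma)$, so for each $\gamma$ with $\delta(V_\gamma)>0$ the cocycles $u$ for which $u^\gamma$ is a coboundary form a proper complex subspace of $C(\fg)$. The cocycles with values in $\fg_s$ form a real form of $C(\fg)$, and so one of them avoids all of these subspaces. Write it as $u_i=(1-x_i)v_i$ with $v_i\in\fg_s$. Then $(v,0)\in\ker dm$, and we take a curve in $\mathcal M$ with this tangent vector.
\end{proof}

The next lemma shows that invariant subspaces do not survive along this curve.

\begin{lem}\label{limit}
Let $\tau_k\to0$ with $\tau_k\ne0$, and let $P_k\subset\fg$ be a subspace stable under the three elements $y_i(\tau_k)$. If $P_k$ converges to an $L$-stable subspace $P$, then $P=0$ or $P=\fg$.
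\end{lem}

\begin{proof}
Choose an $L$-stable complement $P'$ to $P$. For $\xi\in\fg$, let $\phi(\xi)\in\Hom(P,P')$ be the restriction of $\ad\xi$ to $P$ followed by the projection to $P'$. The map $\phi$ is $L$-equivariant, and its kernel is the subalgebra stabilizing $P$.

For large $k$, the space $P_k$ is the graph of some $f_k\in\Hom(P,P')$, and $f_k\to0$. Apply $y_i(\tau_k)$ to $v+f_kv$, where $v\in P$. The result has components
\[
x_iv+O(\tau_k)\in P\qquad\text{and}\qquad x_if_kv+\tau_k\phi(u_i)x_iv+o(\tau_k)\in P'.
\]
It lies on the graph of $f_k$, and so
\[
f_k-x_if_kx_i^{-1}=\tau_k\phi(u_i)+o(\tau_k).
\]
After dividing by $\tau_k$, we see that the cocycle $\phi(u)$ is a limit of coboundaries. These form a linear subspace of a finite-dimensional space, so $\phi(u)$ is itself a coboundary. Taking the component of weight $\gamma$ under $\fz$, we find that each $\phi(u^\gamma)$ is a coboundary.

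Suppose that $\phi$ is nonzero on $V_\gamma$. Since $V_\gamma$ is irreducible and $L$ is reductive, $\phi|_{V_\gamma}$ has an $L$-equivariant left inverse, and hence $u^\gamma$ is a coboundary. Therefore $\phi$ vanishes on every $V_\gamma$ with $\delta(V_\gamma)>0$. It also vanishes on $\fl$. By (S3) it vanishes identically, so $P$ is an ideal of the simple Lie algebra $\fg$.
\end{proof}

\begin{lem}\label{irred}
For all sufficiently small $\tau\neq0$ we have $\fg^{y(\tau)}=0$, and the three groups $g_i(\tau)D_ig_i(\tau)^{-1}$ together act irreducibly on $\fg$.
\end{lem}

\begin{proof}
If the first assertion fails, there are lines fixed by $y(\tau_k)$ for a sequence of nonzero $\tau_k\to0$. A subsequence converges to a line in $\fg^x=\fz$. This line is $L$-stable, contrary to Lemma \ref{limit}.

If the second assertion fails, we obtain in the same way proper nonzero subspaces $P_k$, stable under the three groups and hence under $y(\tau_k)$, which converge to a proper nonzero subspace $P$. Then $P$ is stable under $D_1$, $D_2$ and $D_3$. The Zariski closure of the group that they generate contains $[L,L]$ by (S1), and maps onto $L/[L,L]$ by (S2). So $P$ is $L$-stable, and Lemma \ref{limit} is again contradicted.
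\end{proof}

\begin{proof}[Proof of Proposition~{\rm\ref{deform}}]
Fix a small $\tau\ne0$. The conclusions of Lemma \ref{irred}, and the equalities \eqref{samecent}, hold on a neighbourhood $\Omega$ of $(g(\tau),\zeta(\tau))$ in $\mathcal M$. (Irreducibility is an open condition because Grassmannians are compact.) On $\Omega$ we have $\fg^y=0$, so by Lemma \ref{weil}(i) the differential of $m$ is already surjective in the directions of $G_s^3$. By the implicit function theorem, the projection $\Omega\to Z_1\times Z_2\times Z_3$ is an open map.

For almost every $\zeta_i\in Z_i$, the element $x_i\zeta_i$ generates a dense subgroup of $D_i$. Choose a point of $\Omega$ at which this holds for all three $i$. At this point the group $\Gamma=\langle y_1,y_2,y_3\rangle$ acts irreducibly on $\fg$. It is also infinite, because $\fz\ne0$ and so some $Z_i$ is nontrivial by (S2). The Lie algebra of its Zariski closure is then a nonzero $\Gamma$-stable subspace of $\fg$. Hence $\Gamma$ is Zariski dense.

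We claim that the same is true at all nearby points of $\Omega$. By Jordan's theorem there is an integer $J\ge1$ such that every finite subgroup of $GL(\fg)$ satisfies the law $[a^J,b^J]=1$. This law fails in $G$, and therefore fails for some two words in the generators of $\Gamma$. It fails for the same words at nearby points. So nearby triples generate infinite groups, and these groups still act irreducibly, which proves the claim.

Elements of finite order are dense in each $D_i$. Using the openness of the projection once more, we find a nearby point at which every $y_i$ has finite order. This triple is dense, and it satisfies \eqref{rigid} by \eqref{samecent} and (S4). Each $y_i$ is conjugate in $G_s$ to an element of $T_c$, and so lies in the identity component.
\end{proof}

\begin{exa}\label{g2}
Let $G$ have type $G_2$, with short simple root $\alpha$ and long simple root $\beta$, and take $L=T$. Choose an irrational $u$, and put $x_i=e(X_i)$, where the values of $(\alpha,\beta)$ on $X_1,X_2,X_3$ are
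\[
(\tfrac13,0),\qquad(u,-2u),\qquad(-\tfrac13-u,2u).
\]
The positive roots in $\Phi_1$ are $\beta$, $3\alpha+\beta$ and $3\alpha+2\beta$. The only one in $\Phi_2$ is $2\alpha+\beta$, and $\Phi_3$ is empty. Thus \eqref{count} holds, as $3+1+0=6-2$. Since $x_3$ is regular, (S1) and (S2) hold. The root spaces of $\pm\alpha$ and $\pm(\alpha+\beta)$ have defect $1$, and they generate $\fg$. The triple lies in $T_c$, so it is a seed for every $G_s$, that is, for both real forms of $G_2$.
\end{exa}

\section{A Construction of Seeds}

\subsection{Hypergeometric groups}

We first record what we need from \cite{BH}.

\begin{thm}[Beukers--Heckman]\label{bh}
Let $n\ge2$, and let $a_1,\dots,a_n,b_1,\dots,b_n$ be real numbers which are distinct modulo $1$. There are $A,B\in GL_n(\C)$ with exponents $(a_j)$ and $(b_j)$ such that $R=BA^{-1}$ satisfies $\operatorname{rank}(R-1)=1$. They have the following properties.
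\begin{enumerate}
\item They preserve a nondegenerate Hermitian form. Reduce the $2n$ numbers into a half-open interval of length $1$ and list them in increasing order, and let $k_j$ be the position of $a_j$. Then the signature $(p,q)$ satisfies
\begin{equation}\label{signature}
|p-q|=\Bigl|\sum_j(-1)^{k_j}\Bigr| .
\end{equation}
In particular, the form is definite if the two sets interlace.
\item The conjugates $A^kRA^{-k}$, $k\in\Z$, generate an irreducible group, unless some nontrivial rotation of the circle preserves both $\{e(a_j)\}$ and $\{e(b_j)\}$.
\end{enumerate}
\end{thm}

\begin{proof}
These statements are contained in Theorems 3.5, 4.3, 4.5 and 5.3 of \cite{BH}.
\end{proof}

It is convenient to allow a scalar factor in $R$.

\begin{lem}\label{block}
Let $X_1=(c+t,c,\dots,c)$, $X_2$ and $X_3$ be vectors in $\R^n$ whose $3n$ entries have sum zero, with $t\notin\Z$. Let the $a_j$ be the entries of $X_2$ increased by $c$, and let the $b_j$ be the entries of $-X_3$. Suppose that these $2n$ numbers are distinct modulo $1$.

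Then there are $x_1,x_2,x_3\in U(p,q)$ with product $1$ and exponents $X_1,X_2,X_3$, where $(p,q)$ is given by \eqref{signature}. Each is conjugate in $U(p,q)$ to a diagonal matrix. If $t$ is irrational and no nontrivial rotation preserves $\{e(b_j)\}$, then the Zariski closure of $\langle x_1,x_2,x_3\rangle$ contains $SL_n$.
\end{lem}

\begin{proof}
In Theorem \ref{bh} we have $\det R=e(t)\ne1$, so $R$ has exponents $(t,0,\dots,0)$. Take $x_1=e(c)R$, $x_2=e(-c)A$ and $x_3=B^{-1}$. These matrices are diagonalizable with eigenvalues of modulus $1$. The eigenspaces of each are therefore mutually orthogonal and nondegenerate, which gives the statement about conjugacy.

Let $t$ be irrational, and let $\fh$ be the Lie algebra of the Zariski closure of $\langle R,A\rangle$. The closure of $\langle R\rangle$ is connected, so $\fh$ acts irreducibly by Theorem \ref{bh}(ii). Moreover $\fh$ contains a projector $\pi$ onto a line $\ell$. Write $\fh=\fh_{-1}\oplus\fh_0\oplus\fh_1$ according to the eigenvalues of $\ad\pi$, so that $\fh_{-1}\subset\Hom(\ell,\ker\pi)$ and $\fh_1\subset\Hom(\ker\pi,\ell)$. The subspace $\ell+\fh_{-1}\ell$ is $\fh$-stable, and hence $\fh_{-1}=\Hom(\ell,\ker\pi)$. Dually, $\fh_1=\Hom(\ker\pi,\ell)$. These two spaces generate $\mathfrak{sl}_n$. The scalar factors do not change the image in $PGL_n$, and the lemma follows.
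\end{proof}

The condition on rotations is automatic if the $b_j$ lie in an interval of length less than $1/2$.

\begin{rek}\label{goursat}
Suppose that a triple in $L$ has dense image in each simple factor of the adjoint group of $L$. By Goursat's lemma, its Zariski closure contains $[L,L]$ unless an isomorphism between two factors identifies the two images of the triple. Below, the only isomorphic factors will be two copies of $PGL_2$. To separate them it suffices that some $x_i$ has nonconjugate images in the two.
\end{rek}

\subsection{The classical groups}

In type $A_{n-1}$ we can take $L=T$. Let $X_1=(t,0,\dots,0)$ with $t$ irrational, let $X_2$ be generic, and put $X_3=-X_1-X_2$ and $x_i=e(X_i)$. Then $N_1=\binom{n-1}2$ and $N_2=N_3=0$, which gives \eqref{count}. Conditions (S1) and (S2) hold because $x_2$ is regular. The root spaces in the first row and column have defect $1$, and they generate $\fg$. This is a seed for every $G_s$.

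For the other classical types we need hypergeometric groups of every signature with many pairs of opposite exponents.

\begin{lem}\label{pairs}
Let $n=p+q\ge2$, and let $k$ be $n-1$ or $n-2$. There are $2n$ distinct nonzero numbers $a_j,b_j\in(-\frac14,\frac14)$ satisfying \eqref{signature}, such that $\sum b_j-\sum a_j$ is irrational and
\[
\#\{i<j:a_i+a_j=0\}+\#\{i<j:b_i+b_j=0\}=k .
\]
\end{lem}

\begin{proof}
Take $0<c_1<\dots<c_{n-1}<f<\frac14$, one further number $f'$, and a set $J\subset\{1,\dots,n-1\}$ of size $\lfloor n/2\rfloor$. Put both of $\pm c_j$ among the $a$'s if $j\in J$, and among the $b$'s otherwise. Put $f$ among the $b$'s. Put $f'$ among the $a$'s if $n$ is odd, and among the $b$'s if $n$ is even.

First let $0<f'<c_1$. Then $f'$ has position $n$, and $\pm c_j$ have positions $n\pm j$. If $n$ is odd and $J$ has $l$ odd elements, the right side of \eqref{signature} is $|n-4l|$. As $l$ runs from $0$ to $(n-1)/2$, this takes every odd value from $1$ to $n$. If $n$ is even and $J$ has $l$ even elements, we again obtain $|n-4l|$, now for $0\le l\le n/2-1$. This covers the values congruent to $n$ modulo $4$.

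For the remaining values, let $n$ be even and $1\in J$, and place $f'$ just to the right of $c_1$. Then $\pm c_1$ have adjacent positions and contribute $0$, while the other $\pm c_j$ keep their positions. If $J\setminus\{1\}$ has $l$ odd elements we obtain $|n-2-4l|$, and $l$ can be any integer from $0$ to $n/2-1$.

So far there are $n-1$ opposite pairs. To obtain $n-2$, move the single point $c_1$ slightly. Finally, a small change of $f$ makes $\sum b_j-\sum a_j$ irrational. Neither change affects the order.
\end{proof}

\begin{lem}\label{classical}
In types $B_n$ and $C_n$ with $n\ge2$, and in type $D_n$ with $n\ge4$, every $G_s$ has a seed, up to isomorphism.
\end{lem}

\begin{proof}
Let $L$ be the image of $GL_n=GL(U)$. The roots are $\pm\ep_i\pm\ep_j$, together with $\pm\ep_i$ in type $B$ and $\pm2\ep_i$ in type $C$. The piece $V$ of degree $1$ is $U$, $\Sym^2U$ or $\Lambda^2U$ in types $B$, $C$ and $D$ respectively.

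If $s$ is the image of a diagonal matrix with $p$ entries $1$ and $q$ entries $-1$, then $G_s$ contains the image of $U(p,q)$, and is locally isomorphic to $SO(2p+1,2q)$, $Sp(p,q)$ or $SO(2p,2q)$. In types $C$ and $D$, if $s$ is the image of the scalar $i$, then $G_s$ contains the image of $U(n)$, and is locally isomorphic to $Sp_{2n}(\R)$ or $SO^*(2n)$. These are all the forms required.

Apply Lemma \ref{pairs} with the appropriate signature, taking $k=n-1$ in types $B$ and $C$, and $k=n-2$ in type $D$. With $t=\sum b_j-\sum a_j$, Lemma \ref{block} gives a triple with exponents
\[
X_1=(t,0,\dots,0),\qquad X_2=(a_j),\qquad X_3=(-b_j),
\]
whose Zariski closure contains $SL_n$. The only one-dimensional $V_\gamma$ are $\Lambda^2U$ and its dual in type $B_2$, and $x_1$ does not fix these. So (S1) holds. The vector $(1,0,\dots,0)$ annihilates $\Phi_1$ and has nonzero projection to the line $\fz$, which gives (S2).

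The positive roots outside $\Phi_1$ are those involving $\ep_1$. There are $2n-1$ of them in types $B$ and $C$, and $2n-2$ in type $D$. Also $N_2+N_3=k$. This proves \eqref{count}. Finally, $\delta(V)$ equals
\[
n-(n-1),\qquad n-k,\qquad (n-1)-k
\]
in the three types. It is $1$ in each case, which gives (S3).
\end{proof}

\subsection{The groups $F_4$, $E_7$ and $E_6$}

In this subsection $t$ and $u$ are real numbers such that $1,t,u$ are linearly independent over $\Q$ and
\[
0<u<t<2u<\tfrac1{100}.
\]
Thus a rational combination of $t$ and $u$ is an integer only when its coefficients vanish. From now on all of our triples lie in the compact form of $L$. Such a triple lies in $L\cap G_s$ for every $s$ in the centre of $L$, so one triple gives seeds for several real forms.

\begin{lem}\label{f4}
The three real forms of $F_4$ have seeds.
\end{lem}

\begin{proof}
The roots are $\pm\ep_i$, $\pm\ep_i\pm\ep_j$ and $\frac12(\pm\ep_1\pm\ep_2\pm\ep_3\pm\ep_4)$. Take the simple roots
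\[
\alpha_1=\ep_1-\ep_2,\quad\alpha_2=\ep_2-\ep_3,\quad\alpha_3=\ep_3,\quad\alpha_4=\tfrac12(\ep_4-\ep_1-\ep_2-\ep_3),
\]
and let $L$ have roots $\pm\alpha_1,\pm\alpha_3$. Put
\[
X_1=(t,0,t,0),\qquad X_2=(u,-u,u,u),\qquad X_3=(0,-t,-u,-u).
\]
The characters $\ep_1+\ep_2$ and $\ep_4$ vanish on $X_1+X_2+X_3$, so the central components have sum zero. The values of $|\alpha_1|$ on the $X_i$ are $(t,2u,t)$, and those of $|\alpha_3|$ are $(t,u,u)$. Both triples satisfy the strict triangle inequalities. For $n=2$ and small exponents these inequalities are the interlacing condition. Lemma \ref{block} therefore gives dense triples in the two factors $SU(2)$, and multiplying by the central components we obtain a triple $x$ with product $1$ and exponents $X_i$. The element $x_2$ separates the two factors as in Remark \ref{goursat}. The only one-dimensional $V_\gamma$ have roots $\pm(\ep_1+\ep_2)$, and $x_1$ does not fix them. So (S1) holds.

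The vectors $X_1$ and $X_2$ are proportional to a long root and a short root, so $\Phi_1$ and $\Phi_2$ have types $C_3$ and $B_3$. Also $\Phi_3=\{\pm\ep_1,\pm(\ep_3-\ep_4)\}$. Hence \eqref{count} holds, as $9+9+2=24-4$. The annihilator of $\Phi_3$ consists of the vectors $(0,b,c,c)$, and it maps onto $\fz$. This is (S2).

The $V_\gamma$ with roots $\ep_j$ and $\ep_j\pm\ep_3$, for $j=1,2$, has defect $6-2-2-1=1$. With its dual and $\fl$ it generates the maximal Levi subalgebra of type $B_3$. The $V_\gamma$ with roots $\frac12(\ep_4\pm(\ep_1-\ep_2)\pm\ep_3)$ has defect $4-2-1-0=1$, and it lies in degree $1$ for that subalgebra. This gives (S3).

Let $s$ be trivial on $\alpha_1$ and $\alpha_3$, with $(\alpha_2(s),\alpha_4(s))$ equal to $(1,1)$, $(1,-1)$ or $(-1,1)$. Then \eqref{dimk} equals $52$, $36$ or $24$, and we obtain the three forms.
\end{proof}

For $E_7$ we use the maximal Levi subgroup which is the image of $GL_7=GL(U)$. The pieces of degree $1$ and $2$ are $\Lambda^3U$ and $\Lambda^6U$. The roots are
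\[
\ep_i-\ep_j,\qquad\pm(\ep_i+\ep_j+\ep_k),\qquad\pm(S-\ep_i),
\]
with distinct indices, where $S=\ep_1+\dots+\ep_7$. We refer to these three kinds as differences, triples and sextuples.

\begin{lem}\label{e7}
The four real forms of $E_7$ have seeds.
\end{lem}

\begin{proof}
Write $U=U_1\oplus U_2\oplus U_3$ with dimensions $3,2,2$, and let $L$ be the image of the block diagonal subgroup. Put
\[
\begin{array}{rlccc|cc|ccl}
X_1=&(&-2t,&t,&t&-2t,&t&-2t,&t&),\\
X_2=&(&4u,&u,&-2u&u,&-2u&u,&-2u&),\\
X_3=&(&-3t,&t-2u,&2t-u&3t,&u-2t&0,&t+u&).
\end{array}
\]
The entries in each block have sum zero. We apply Lemma \ref{block} to each block, with $c=t$. The numbers $b_j$ and $a_j$ interlace, since
\begin{gather*}
u-2t<t-2u<2u-t<t+u<3t<t+4u,\\
-3t<t-2u<2t-u<t+u,\qquad -t-u<t-2u<0<t+u .
\end{gather*}
So we obtain a unitary triple whose closure contains the special linear group of each block after projection. The ratios of the eigenvalues of $x_3$ on $U_2$ and $U_3$ are $e(\pm(5t-u))$ and $e(\pm(t+u))$, so Remark \ref{goursat} applies. The only one-dimensional $V_\gamma$ are $\Lambda^3U_1$ and its dual, and $x_2$ acts on the former by $e(3u)$. This proves (S1).

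The values of $S$ on the $X_i$ are $-2t$, $u$ and $2t-u$. Counting differences, triples and sextuples up to sign, we find
\[
N_1=9+18+3=30,\qquad N_2=6+12+3=21,\qquad N_3=0+4+1=5 .
\]
The triples in $\Phi_3$ have indices $146$, $257$, $137$ and $356$, and the sextuple is $S-\ep_3$, the sum of the first two. The total is $56=63-7$, as required by \eqref{count}.

The annihilator of $\Phi_3$ consists of the vectors
\[
(a,\ a+2b+c,\ b\mid -a-c,\ -b-c\mid c,\ -a-b).
\]
Their block sums are $2a+3b+c$, $-a-b-2c$ and $-a-b+c$. These forms have determinant $3$, so (S2) holds.

Both $\Hom(U_1,U_2)$ and $\Hom(U_1,U_3)$ have defect $6-3-2-0=1$. With their duals and $\fl$ they generate $\mathfrak{gl}(U)$. Since $\delta(\Lambda^3U)=35-18-12-4=1$, some $V_\gamma\subset\Lambda^3U$ has positive defect. This gives (S3).

Let $s$ be $-1$ on a sum of blocks of total dimension $0$, $5$, $2$ or $3$, and $1$ on the remaining blocks. The number of positive roots trivial on $s$ is then $63$, $11+20+5$, $11+15+5$ or $9+16+3$. So \eqref{dimk} equals $133$, $79$, $69$ or $63$.
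\end{proof}

\begin{lem}\label{e6}
The compact form of $E_6$ and the forms $E_{6(2)}$ and $E_{6(-14)}$ have seeds.
\end{lem}

\begin{proof}
Keep the notation of the last proof, and put $U'=U_1\oplus U_3$. Let $M\supset L$ be the centralizer in $E_7$ of the cocharacter with weight $-1$ on $U'$ and $2$ on $U_2$. Its Lie algebra is the sum of $\mathfrak{gl}(U')\oplus\mathfrak{gl}(U_2)$, the modules
\[
\Lambda^2U'\otimes U_2,\qquad\Lambda^4U'\otimes\Lambda^2U_2,
\]
and their duals. This is a Levi subgroup of type $E_6$. We take the image of $x$ in its adjoint group.

Conditions (S1) and (S2) are inherited, since the annihilators of the $\Phi_i$ can only grow when we discard roots. Counting only the roots of $M$, we have
\[
N_1=4+9+2=15,\qquad N_2=2+7+2=11,\qquad N_3=0+3+1=4,
\]
with total $30=36-6$. The module $\Hom(U_1,U_3)$ has defect $1$, and $\delta(\Lambda^2U'\otimes U_2)=20-9-7-3=1$. This gives (S3) as before.

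Take $s=1$, or $s=-1$ on $U_3$ only, or $s=-1$ on $U_2\oplus U_3$. The number of positive roots of $M$ trivial on $s$ is $36$, $5+8+3$ or $5+12+3$. So \eqref{dimk} equals $78$, $38$ or $46$.
\end{proof}

\subsection{The group $E_8$}

Here one of the blocks has rank $5$ and is not hypergeometric. Its eigenvalue multiplicities are those of the odd family in Simpson's list \cite{Si2}. We will obtain it by interpolating between two sums of hypergeometric triples, using the following convexity theorem.

\begin{thm}[Meinrenken--Woodward]\label{convex}
Parametrize the conjugacy classes of $SU(n)$ by their exponents $\lambda_1\le\dots\le\lambda_n\le\lambda_1+1$ with $\sum\lambda_j=0$. Then the set of triples of classes which contain three matrices with product $1$ is convex.
\end{thm}

\begin{proof}
This is proved in \cite{MW}, and the defining inequalities are given in \cite{AW}.
\end{proof}

\begin{lem}\label{rank5}
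Let $\theta\in(1,2)$ be irrational. There are $R,A,B\in U(5)$ with $RA=B$ and with exponents
\[
\tfrac19(0,0,0,\theta+3,\theta+3),\qquad\tfrac19(0,3,3,6,6),\qquad\tfrac19(\theta+1,4,5,\theta+5,9)
\]
respectively. The Zariski closure of $\langle R,A\rangle$ contains $SL_5$.
\end{lem}

\begin{proof}
We measure exponents in units of $1/9$. First consider the endpoints $\theta=1$ and $\theta=2$. There we split the exponents of $A$ and $B$ into three blocks, written as $(A;B)$:
\[
\begin{array}{llll}
\theta=1:&(6;\,6),&(0,3;\,2,5),&(3,6;\,4,9);\\
\theta=2:&(3;\,3),&(0,6;\,4,7),&(3,6;\,5,9).
\end{array}
\]
On the blocks of size $1$ take $R=1$. In each block of size $2$ the exponents interlace, and their sums differ by $\theta+3$. So Theorem \ref{bh} gives unitary solutions at both endpoints.

For $1\le\theta\le2$, each of the three lists in the statement is nondecreasing, has spread less than $9$, and depends affinely on $\theta$. The sum of the third list is the sum of the first two. Subtract from each list its mean, and apply Theorem \ref{convex} to the classes of $R$, $A$ and $B^{-1}$. This gives a unitary solution for every $\theta\in[1,2]$.

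Now let $\theta$ be irrational, and decompose $\C^5$ into irreducible summands. Let $\omega=e(1/3)$. Neither $\omega$ nor $\omega^2$ is an eigenvalue of $B$, so the corresponding eigenspaces of $A$ meet $\ker(R-1)$ trivially. On a summand where $R-1$ has rank $k$, each of $\omega$ and $\omega^2$ therefore occurs in $A$ at most $k$ times. The ranks add up to $2$, as do the multiplicities, so each occurs exactly $k$ times. The eigenvalue $1$ of $A$ occurs in only one summand.

If the representation is reducible, it follows that there is a summand with $k=1$ or $k=2$, of dimension $2k$, on which $A$ has only the eigenvalues $\omega$ and $\omega^2$. If $k=2$, then on this summand $R$ and $A$ are affine functions of two involutions. This is impossible, because irreducible representations of a dihedral group have dimension at most $2$. If $k=1$, then taking determinants shows that two exponents of $B$ have sum congruent to $\theta+3$ modulo $9$. But the sums of two exponents in which $\theta$ has coefficient $1$ are congruent to $\theta$, $\theta+1$, $\theta+5$ or $\theta+6$. So the representation is irreducible.

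Let $H$ be the Zariski closure of $\langle R,A\rangle$. The closure of $\langle R\rangle$ is connected, so $R\in H^\circ$, and the Lie algebra of $H$ contains a projector of rank $2$. If $P$ is an irreducible $H^\circ$-submodule, then $\C^5=P+AP+A^2P$. So $\C^5$ is a direct sum of at most three modules of equal dimension, and $P=\C^5$. A connected irreducible subgroup of $GL_5$ either contains $SL_5$ or lies in a conjugate of $\C^*\cdot SO_5$. In the second case every element of its Lie algebra has spectrum symmetric about its mean, which is false for a projector of rank $2$.
\end{proof}

We use the homomorphism $SL_9\to E_8$, for which $\fg=\mathfrak{sl}_9\oplus\Lambda^3\C^9\oplus(\Lambda^3\C^9)^*$. The roots are the differences $\ep_i-\ep_j$ and the triples $\pm(\ep_i+\ep_j+\ep_k)$, with $\sum\ep_i=0$. If $U\subset\C^9$ is spanned by the first eight coordinates, then $GL(U)$ maps onto a maximal Levi subgroup, whose piece of degree $1$ is $\Lambda^3U$.

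\begin{lem}\label{e8}
The three real forms of $E_8$ have seeds.
\end{lem}

\begin{proof}
Write $\C^9=U_1\oplus U_2\oplus U_3$ with dimensions $5,3,1$, so that $U=U_1\oplus U_2$. Let $L$ be the image of the block diagonal subgroup of $SL_9$. Fix an irrational $\theta\in(1,2)$, and define unitary matrices $R,A,B$ with $RA=B$ as follows. On $U_1$ use Lemma \ref{rank5}. On $U_3$ let all three be $1$. On $U_2$ use Theorem \ref{bh}, with exponents
\[
\tfrac19(0,0,\theta+3),\qquad\tfrac19(0,3,6),\qquad\tfrac19(\theta,4,8).
\]
The last two lists interlace, and no nontrivial rotation preserves the last one. By Lemma \ref{block}, the closure of this block contains $SL_3$.

Put $q=\theta/27$, $d=4/9$ and $t=q+d$, and let
\[
x_1=e(-t)R,\qquad x_2=e(d)A,\qquad x_3=e(q)B^{-1}.
\]
Then $x_1x_2x_3=1$. Since $3t\equiv(\theta+3)/9$ modulo $1$, the exponents are, modulo $1$ and up to order within the blocks,
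\begin{align*}
X_1&=(2t,\ 2t,\ -t,\ -t,\ -t\mid 2t,\ -t,\ -t\mid -t),\\
X_2&=\tfrac19(4,\ 7,\ 7,\ 1,\ 1\mid 4,\ 7,\ 1\mid 4),\\
X_3&=(q,\ q+d,\ q-d,\ d-2q,\ 2d-2q\mid q-d,\ q-2d,\ -2q\mid q).
\end{align*}
Each list has integral sum, so the $x_i$ lie in $SU(9)$. By Remark \ref{goursat}, the Zariski closure contains $[L,L]$. The only one-dimensional $V_\gamma$ are $\Lambda^3U_2$ and its dual, and $x_2$ acts on the former by $e(1/3)$. This proves (S1).

We next count the differences and triples in each $\Phi_i$, up to sign.

For $X_1$ there are $3+15$ differences. A triple must have one entry $2t$ and two entries $-t$. There are $45$ such triples, of which $30$ lie in $\Lambda^3U$. So $N_1=63$.

For $X_2$ there are $9$ differences. A triple must have numerators $(1,1,7)$, $(4,4,1)$ or $(7,7,4)$. There are $27$ such triples, of which $9+3+6=18$ lie in $\Lambda^3U$. So $N_2=36$.

For $X_3$ there are $2$ differences. As $q$ is irrational, a triple must have two entries of the form $q+jd$ and one of the form $-2q+jd$. The values of $j$ are $0,0,1,-1,-1,-2$ for the first form and $0,1,2$ for the second. The three values of $j$ must have sum divisible by $9$, and hence sum zero. Among the first six values there are $3$, $5$ and $3$ pairs with sum $0$, $-1$ and $-2$. Without the last coordinate, there are $2$, $3$ and $2$. So there are $11$ triples, of which $7$ lie in $\Lambda^3U$, and $N_3=13$.

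The total is $63+36+13=120-8$, which is \eqref{count}. The roots in $\Phi_3$ vanish on the displayed vector $X_3$ identically in $q$ and $d$. Its block sums on $U_2$ and $U_3$ are $-3d$ and $q$, so the annihilator of $\Phi_3$ maps onto $\fz$. This is (S2). For (S3) we have
\[
\delta(\Hom(U_1,U_2))=15-8-5-1=1,\qquad\delta(\Lambda^3U)=56-30-18-7=1 .
\]
The first module, with its dual and $\fl$, generates the maximal Levi subalgebra $\mathfrak{gl}(U)$. The second contains a $V_\gamma$ of positive defect, lying in degree $1$.

Finally, let $s$ act on $(U_1,U_2,U_3)$ by $(1,1,1)$, $(-1,1,-1)$ or $(1,-1,-1)$. The number of positive roots trivial on $s$ is $120$, $18+46$ or $16+40$. So \eqref{dimk} equals $248$, $136$ or $120$.
\end{proof}

It remains only to collect these results.

\begin{proof}[Proof of Theorem~{\rm\ref{thm2}}]
The adjoint group of $W$ is one of the forms $G_s$. We have found a seed for each of these: in Example \ref{g2} for type $G_2$, before Lemma \ref{pairs} for type $A$, and in Lemmas \ref{classical}, \ref{f4}, \ref{e7}, \ref{e6} and \ref{e8} for the other types. By Proposition \ref{deform}, the identity component of $G_s$ contains a dense rigid triple.

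The image of $W(\R)$ contains this identity component. Lift the first two elements to $W(\R)$, and define the third to be the inverse of their product. The kernel of $W\to G$ is finite and central, so the three lifts have finite order and generate a Zariski dense subgroup. Their adjoint actions are unchanged, and so \eqref{rigid} still holds.
\end{proof}

\section{A Listing of the Seeds}

Table \ref{table} summarizes the construction. The second column gives the semisimple type of $L$, and the third gives the numbers $N_i$ of Remark \ref{counting}. By \eqref{samecent}, the element $y_i$ of the resulting dense rigid triple has a centralizer of dimension $r+2N_i$. In the classical rows, the entry for $N_2+N_3$ is divided between the two elements as in Lemma \ref{pairs}. The last column lists the noncompact forms obtained. The compact form is obtained in every row.

\begin{table}[ht]
\caption{The seeds and their real forms}\label{table}
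\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|l}
$G$ & $L$ & $N_1,\ N_2,\ N_3$ & Noncompact forms\\
\hline\hline
$A_{n-1}$ & torus & $\binom{n-1}{2},\ 0,\ 0$ & $SU(p,q)$\\
$B_n$ & $A_{n-1}$ & $(n-1)^2;\ N_2+N_3=n-1$ & $SO(2p+1,2q)$\\
$C_n$ & $A_{n-1}$ & $(n-1)^2;\ N_2+N_3=n-1$ & $Sp(p,q)$, $Sp_{2n}(\R)$\\
$D_n$ & $A_{n-1}$ & $(n-1)(n-2);\ N_2+N_3=n-2$ & $SO(2p,2q)$, $SO^*(2n)$\\
\hline
$G_2$ & torus & $3,\ 1,\ 0$ & $G_{2(2)}$\\
$F_4$ & $A_1A_1$ & $9,\ 9,\ 2$ & $F_{4(-20)}$, $F_{4(4)}$\\
$E_6$ & $A_2A_1A_1$ & $15,\ 11,\ 4$ & $E_{6(-14)}$, $E_{6(2)}$\\
$E_7$ & $A_2A_1A_1$ & $30,\ 21,\ 5$ & $E_{7(-25)}$, $E_{7(-5)}$, $E_{7(7)}$\\
$E_8$ & $A_4A_2$ & $63,\ 36,\ 13$ & $E_{8(-24)}$, $E_{8(8)}$
\end{tabular}
\end{table}

\end{document}
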